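\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SW}{\mathrm{SW}_1}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title[Sharp $L^1$ discrepancy bounds]
{Sharp $L^1$ discrepancy bounds for rotated polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11K38; Secondary 42B10, 52B11}
\keywords{Irregularities of distribution, $L^1$ discrepancy, convex polytope,
half-space, sliced Wasserstein distance}

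\begin{document}

\begin{abstract}
Let $P\subset\R^d$, $d\geq2$, be a convex polytope. We prove that every
set of $N$ points in the unit torus has $L^1$ discrepancy at least
\[
 c_P(\log N)^d
\]
with respect to the translated, rotated and dilated copies of $P$. Hence
the upper bounds of Beck and Chen in the plane, and of Brandolini, Colzani
and Travaglini in higher dimensions, are optimal. Nonnegative weights do
not improve the order. For half-spaces we prove the lower bound
$c\log N$. This bound is attained by weighted points, and it shows that
$(\log N)/N$ is the optimal quantization error of a smooth compactly
supported density in the sliced $1$-Wasserstein distance. The proofs rest
on rescaled bumps whose representation cost is independent of the scale,
and on the behavior of thin boxes under small rotations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Discrepancy theory asks how accurately a finite point set can reproduce the
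volumes of a family of test sets. When the family is invariant under
rotations, the mean square error grows like a power of the number of
points. For test sets with flat faces, however, the error can concentrate
on very few orientations, and its mean absolute value can be
polylogarithmic. Mean square estimates then give no direct information
about the typical size of the error in $L^1$.

We fix $d\geq2$ and a convex polytope $P\subset\R^d$ with nonempty
interior. A \emph{weighted $N$-point set} is a measure
\[
 \nu=\sum_{i=1}^N\gamma_i\delta_{x_i},\qquad
 x_i\in[0,1)^d,\quad\gamma_i\geq0,\quad\sum_{i=1}^N\gamma_i=N,
\]
extended periodically to $\R^d$. Ordinary point sets have $\gamma_i=1$.
The $L^1$ discrepancy of $\nu$ with respect to the similar copies of $P$ is
\begin{equation}\label{eq:D}
 \D(\nu;P):=\int_0^1\int_{\SO(d)}\int_{[0,1)^d}
 \bigl|\nu(x+\lambda OP)-N\lambda^d|P|\bigr|\dd x\dd O\dd\lambda .
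\end{equation}
The invariant measures on $\SO(d)$ and on spheres have total mass one.

The $L^2$ analogue of \eqref{eq:D} is at least $cN^{1/2-1/(2d)}$ for every
point set, by a theorem of Beck \cite{Beck}; see also Montgomery
\cite{Montgomery}, and Alexander \cite{Alexander} for half-planes. In 1993,
Beck and Chen discovered that the $L^1$ norm behaves quite differently. They
constructed planar point sets with $L^1$ discrepancy $O((\log N)^2)$, both
for half-planes \cite{BC1} and for the similar copies of a convex polygon
\cite{BC2}. A textbook account is given in
\cite[Section~3.2]{Matousek}. Brandolini, Colzani and Travaglini
\cite{BCT} proved the bound $O((\log N)^d)$ for the cubic grid and rotated
polytopes, and Chen and Travaglini \cite{CT} proved the same bound for
half-spaces in a cube.

Logarithmic lower bounds for arbitrary point sets come from a different
setting, in which the test sets are not rotated. Roth \cite{Roth} proved
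the $L^2$ bound $(\log N)^{(d-1)/2}$ for axis-parallel boxes, and Drmota
\cite{Drmota} obtained a bound of that order for homothetic polytopes. In
$L^1$, Hal\'asz \cite{Halasz} proved the bound $(\log N)^{1/2}$ for
axis-parallel boxes. The correct $L^1$ order for those boxes is unknown
when $d\geq3$; see the recent paper of Hinrichs \cite{Hinrichs}. All these
exponents are below $d/2$.

This leaves a basic question: are the logarithms in the theorems of Beck
and Chen forced on every point set, or do they come from the use of grids?
We know of no matching lower bound for \eqref{eq:D} in any dimension
$d\geq2$, and of no unbounded lower bound for half-planes. Our first
result answers the question for all polytopes and all dimensions.

\begin{theorem}\label{thm:polytope}
Let $d\geq2$, let $P\subset\R^d$ be a convex polytope with nonempty
interior, and let $N\geq2$. Every weighted $N$-point set $\nu$ satisfies
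\[
 \D(\nu;P)\geq c_P(\log N)^d,
\]
where $c_P>0$ depends only on $P$. Conversely, there are $N$ distinct
points with unit weights for which $\D(\nu;P)\leq C_P(\log N)^d$.
\end{theorem}

The new assertion is the lower bound. The upper bound follows from
\cite{BC2,BCT}, and we recall the short argument in
Section~\ref{sec:polytope}.

Our second result concerns half-spaces. For probability measures $\mu,\nu$
on $\R^d$, set
\[
 \SW(\mu,\nu):=\int_{\Sph^{d-1}}\int_\R
 \bigl|(\nu-\mu)\{y:\omega\cdot y\leq t\}\bigr|\dd t\dd\omega .
\]
This is the sliced $1$-Wasserstein distance; compare \cite{RPDB}. When
$\nu$ is uniform on $N$ points, $N\,\SW(\mu,\nu)$ is their $L^1$ half-space
discrepancy.

\begin{theorem}\label{thm:half}
Let $d\geq2$ and let $\mu$ be a probability measure on $\R^d$ with bounded
support and bounded density. Every probability measure $\nu$ with at most
$N\geq2$ points in its support satisfies
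\[
 \SW(\mu,\nu)\geq c_\mu\frac{\log N}{N}.
\]
If the density belongs to $C_c^\infty(\R^d)$, then some such $\nu$
satisfies $\SW(\mu,\nu)\leq C_\mu(\log N)/N$.
\end{theorem}

\begin{remark}
In particular, the $L^1$ half-plane discrepancy of $N$ points in a square
is at least $c\log N$. The sharpness assertion in Theorem~\ref{thm:half}
uses unequal weights. For half-planes and equal weights we do not close the
gap between $\log N$ and the bound $(\log N)^2$ of \cite{BC1}.
\end{remark}

Our use of bumps resembles the method by which Li and Wang \cite{LiWang} embed
Besov spaces into $\operatorname{ReLU}^k$ variation spaces. They localize
each Littlewood--Paley block into rescaled bumps, represent a bump of width
$h$ by the ridge dictionary at cost $h^{-k}$, and sum over dyadic scales.
Bumps with vanishing moments also serve as their test functions for lower
bounds. For a dictionary of indicator functions, which corresponds formally
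to $k=0$, the cost does not depend on the scale. We show that for polytopes
the $d$ side lengths of a bump can even be varied independently at bounded
cost. This provides about $(\log N)^d$ test functions. The finite
differences used in the representation are in the spirit of
\cite{Alexander,CMS}, and the mean square bound for a single test function
is of the kind introduced in \cite{Beck,Montgomery}.

Two rotation arguments convert these mean square bounds into an $L^1$
bound. The first shows that heavily overfull thin boxes carry little of the
mean square. The second shows that boxes of different shapes detect large
errors on almost disjoint sets of rigid motions. Their contributions can
therefore be added.

Section~\ref{sec:prelim} constructs the bumps and selects a range of
scales. Section~\ref{sec:local} studies one shape at a time.
Sections~\ref{sec:polytope} and~\ref{sec:half} prove the two theorems with
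their sharpness assertions, and Section~\ref{sec:conclusion} lists the
remaining questions.

The constants in $\lesssim$, $\gtrsim$ and $\simeq$ may depend on $P$, or
on $\mu$ in Section~\ref{sec:half}, but never on $N$ or $\nu$. A dyadic
number is an integer power of $2$, and balls are closed.

\section{Preliminaries}\label{sec:prelim}

We first express a localized function through large homothetic copies of
$P$. We then use this representation to bound the clustering of the points
and to find a long range of scales on which the clustering does not change.

\subsection{Normalization}
We dilate by $M:=N^{1/d}$. Thus $\nu$ is a periodic measure of mass $N$ on
$\T:=\R^d/M\Z^d$, and $\sigma:=\nu-\mathrm dx$ has mean zero. We regard
$g=(x,O)\in\T\times\SO(d)$ as the motion $y\mapsto x+Oy$. The symbols
$\Prob$, $\E$ and $\|\cdot\|_2$ refer to the uniform probability measure on
these pairs. For $u\in\R^d$ and $\Theta\in\SO(d)$, this measure is
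preserved by
\[
 g\mapsto g\tau_u:=(x+Ou,O),\qquad g\mapsto g\Theta:=(x,O\Theta).
\]
We write
\[
 F(g):=\frac1M\int_0^M|\sigma(g(\lambda P))|\dd\lambda,
 \qquad \D:=\D(\nu;P)=\E F .
\]
For a real kernel $k$ and a periodic measure $\eta$, let
$T_k\eta(g):=\int_{\R^d}k(g^{-1}y)\dd\eta(y)$. We use
$\widehat k(\xi)=\int k(y)e^{-i\xi\cdot y}\dd y$ and
$\widehat\eta(\xi)=N^{-1}\int_\T e^{-i\xi\cdot y}\dd\eta(y)$. Parseval's
identity reads
\begin{equation}\label{eq:parseval}
 \|T_k\eta\|_2^2=\sum_{\xi\in(2\pi/M)\Z^d}|\widehat\eta(\xi)|^2
 \int_{\SO(d)}|\widehat k(O\xi)|^2\dd O .
\end{equation}
We also set
\[
 S_\eta(r):=r^d\sum_{0<|\xi|\leq1/r}|\widehat\eta(\xi)|^2,\qquad
 Q_\eta(r):=\frac1N\int_\T\eta(B(y,r))\dd\eta(y).
\]
Taking $k=\one_{B(0,r/2)}$ in \eqref{eq:parseval} gives
\begin{equation}\label{eq:SQ}
 S_\eta(r)\lesssim Q_\eta(r)\qquad\text{if }\eta\geq0 .
\end{equation}

\subsection{Representation by homothetic copies}
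Translating $P$ does not change $\D$. We may therefore fix faces
$\{0\}=P_0\subset P_1\subset\dots\subset P_d=P$ with $\dim P_j=j$. We use
orthonormal coordinates in which $P_j$ spans
$\operatorname{span}(e_1,\dots,e_j)$ and lies in $\{y_j\geq0\}$.
A \emph{shape} is a vector $a\in(0,\infty)^d$ whose smallest entry is
$a_d$. Its box, thickness and volume parameter are
\[
 B_a:=\prod_{j=1}^d[-a_j,a_j],\qquad b:=a_d,\qquad m:=a_1\cdots a_d .
\]

\begin{lemma}\label{lem:corner}
There are constants $0<c_0\leq1/(4d)$ and $C_0$ with the following
property. If $c_0M\geq a_1\geq\dots\geq a_d>0$, then there are a function
$\chi_a$ with $|\chi_a|\leq C_0\one_{C_0B_a}$ and at most $C_0$ points
$u_l\in C_0B_a$ such that
\begin{equation}\label{eq:corner}
 |T_{\chi_a}\sigma(g)|\leq2\sum_lF(g\tau_{u_l})
 \qquad\text{for almost every }g .
\end{equation}
If $a=(r,\dots,r)$, then $\chi_a=\chi(\cdot/r)$ for a fixed nonzero $\chi$.
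If $a_j\geq C_0a_{j+1}$ for all $j<d$, then
\begin{equation}\label{eq:nonvanishing}
 |\widehat\chi_a(\xi)|\gtrsim m
 \qquad\text{whenever }(a_1\xi_1,\dots,a_d\xi_d)\in[c_0,4c_0]^d .
\end{equation}
\end{lemma}

\begin{proof}
We triangulate the tangent cone at each vertex $w$ without adding rays.
Brion's formula \cite{Brion} states that, for $\lambda>0$ and $\xi$ outside
finitely many hyperplanes,
\[
 \widehat{\one_{\lambda P}}(\xi)=\sum_we^{-i\lambda w\cdot\xi}R_w(\xi),
 \qquad
 R_w(\xi)=\sum_\Delta\frac{|\det\Delta|}{\prod_{v\in\Delta}(iv\cdot\xi)},
\]
where $\Delta$ runs over the generating sets of the $d$-dimensional
simplicial cones at $w$. Let $V$ be the set of nonzero vertices. At $w=0$
we choose the generators in $V$. For $v\in V$, let $j(v)$ be the largest
index with $v_j\neq0$. Then $v\in P_{j(v)}$, so $v_{j(v)}>0$. We put
$t_v:=a_{j(v)}$ and
\[
 \chi_a:=\sum_{A\subset V}(-1)^{|A|}\one_{(\lambda+t_A)P+u_A},\qquad
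 t_A:=\sum_{v\in A}t_v,\quad u_A:=-\sum_{v\in A}t_vv .
\]
In $\widehat\chi_a$, the term of the vertex $w$ acquires the factor
$\prod_{v\in V}(1-e^{it_v(v-w)\cdot\xi})$, which vanishes unless $w=0$.
Hence
\begin{equation}\label{eq:chihat}
 \widehat\chi_a(\xi)=R_0(\xi)\prod_{v\in V}(1-e^{it_vv\cdot\xi}).
\end{equation}
Up to null sets, $\chi_a$ is therefore independent of $\lambda$. For small
$c_0$ we have $t_A\leq M/2$, and averaging over $0<\lambda<M/2$ gives
\eqref{eq:corner}.

Each $\Delta$ contributes to \eqref{eq:chihat} the transform of a signed
sum of parallelepipeds contained in $-\sum_v[0,t_v]v$. On this set the
$j$th coordinate is $O(a_j)$, because $v_j\neq0$ implies $t_v\leq a_j$.
This proves the assertions on the support and on the points $u_A$. The
assertion for equal sides follows from \eqref{eq:chihat}, since $R_0$ is
nonzero and homogeneous of degree $-d$.

Finally, put $\zeta_j=a_j\xi_j$ and let all ratios $a_{j+1}/a_j$ tend to
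zero. Then $t_vv\cdot\xi\to v_{j(v)}\zeta_{j(v)}$. List the elements of
$\Delta$ as $v^1,\dots,v^d$ with $j(v^l)$ nondecreasing. Linear
independence gives $j(v^l)\geq l$. Thus $m^{-1}\prod_lt_{v^l}\to0$, unless
$j(v^l)=l$ for all $l$. In the latter case this ratio is one and
$|\det\Delta|=\prod_lv^l_l$. The number $n_P$ of such $\Delta$ is positive:
the triangulation induces one of the cone over each $P_j$, and every
maximal cell over $P_{j-1}$ is a facet of a maximal cell over $P_j$.
Consequently
\[
 m^{-1}\widehat\chi_a(\xi)\longrightarrow
 n_P\prod_{l=1}^d(i\zeta_l)^{-1}
 \prod_{v\in V}\bigl(1-e^{iv_{j(v)}\zeta_{j(v)}}\bigr)
\]
uniformly on $[c_0,4c_0]^d$. The limit has no zeros there if $c_0$ is
small, which proves \eqref{eq:nonvanishing} for large $C_0$.
\end{proof}

With equal sides, this representation controls every smooth rescaled bump.
Positivity of $\nu$ then yields a rough mean square bound.

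\begin{lemma}\label{lem:apriori}
We always have $\D\gtrsim1$. If $\D\leq(\log N)^d$ and
$\Lambda:=(\log N)^{d+1}$, then
\begin{equation}\label{eq:apriori}
 S_\sigma(r)\lesssim\Lambda,\qquad Q_\nu(r)\lesssim\Lambda+r^d,
 \qquad r>0 .
\end{equation}
\end{lemma}

\begin{proof}
We fix a smooth radial $\phi$ with
$\one_{B(0,1)}\leq\phi\leq\one_{B(0,2)}$ and set $f_r:=\nu*\phi(\cdot/r)$.
Its mean is $c_\phi r^d$, where $c_\phi=\int\phi$.

\textbf{Step 1: The $L^1$ estimate.}
The function $\Xi(\xi):=\int|\widehat\chi(O^{-1}\xi)|^2\dd O$ is radial,
real analytic and not identically zero. It is thus positive for
$0<|\xi|\leq\rho_0$, with some $\rho_0\leq c_0$. If $\widehat\psi$ is
smooth and supported in $\{\rho_0/4\leq|\xi|\leq\rho_0\}$, then
\[
 \psi=\int\chi(O^{-1}\cdot)*G_O\dd O,\qquad
 \widehat G_O:=\overline{\widehat\chi(O^{-1}\cdot)}\,\widehat\psi/\Xi,
\]
and $\|G_O\|_{L^1}\lesssim\|\widehat\psi\|_{C^{d+1}}$. For radial $\psi$,
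\eqref{eq:corner} now gives
\[
 \E|\sigma*\psi(\cdot/s)|\lesssim\|\widehat\psi\|_{C^{d+1}}\D,
 \qquad 0<s\leq c_0M .
\]
For $s>c_0M$ the left side vanishes, as the annulus contains no frequency
of the torus. A dyadic partition of frequency space splits
$\phi(\cdot/r)$ into pieces $(r/s)^d\psi_s(\cdot/s)$ of this type, with
$\|\widehat\psi_s\|_{C^{d+1}}\lesssim\min\{1,(s/r)^{d+1}\}$. Since
$\widehat\sigma(0)=0$, summation over $s$ yields
\begin{equation}\label{eq:L1bump}
 \E|f_r-c_\phi r^d|\lesssim\D,\qquad r>0 .
\end{equation}
For a small fixed $r$, the function $f_r$ vanishes on half of $\T$. Hence
$\D\gtrsim1$.

\textbf{Step 2: The $L^2$ estimate.}
Let $r\leq2M$ and $w\geq w_*:=\max\{1,2c_\phi(4r)^d\}$, and define
$s\geq4r$ by $c_\phi s^d=w/2$. Let $U=\{f_r>w\}$ and let $U'$ be its
$s/2$-neighborhood. On $U'$ we have $f_s>w$, so
$f_s\leq2|f_s-c_\phi s^d|$. Only atoms within distance $2r$ of $U$
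contribute to $\int_Uf_r$. Per unit mass, such an atom contributes $O(r^d)$
to this integral and at least $cs^d$ to $\int_{U'}f_s$. By
\eqref{eq:L1bump},
\[
 \E\bigl[f_r^2\one_{\{w<f_r\leq2w\}}\bigr]
 \lesssim w(r/s)^d\D\simeq r^d\D .
\]
As $f_r\lesssim N$, only $O(\log N)$ values $w=2^lw_*$ matter. The set
$\{f_r\leq w_*\}$ contributes at most $Cw_*\min\{\D,r^d\}\lesssim r^d\D$ to
the variance of $f_r$. Therefore
$\E|f_r-c_\phi r^d|^2\lesssim\Lambda r^d$. For $r\leq M$, Parseval's
identity for $f_{r/2}$ and the inequality
$Q_\nu(r)\lesssim r^{-d}\E f_{2r}^2$ give \eqref{eq:apriori}. For $r>M$
both bounds are trivial.
\end{proof}

\subsection{Choice of the range of scales}
In proving the lower bound of Theorem~\ref{thm:polytope}, we may now assume
that $\D\leq(\log N)^d$ and that $N$ is large. Let $0<\delta<1/6$ be a
constant to be fixed in Lemma~\ref{lem:level}. Until then, only the
constants in \eqref{eq:window} and the lower threshold for $N$ depend on
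$\delta$. We put $n:=\lfloor(\log_2N)/(4d)\rfloor$.

\begin{lemma}\label{lem:window}
There are integers $0\leq t_0<t_0+T\leq n$ and a number $q\geq3/4$ with
\begin{equation}\label{eq:window}
 T\gtrsim_\delta(\log N)^{1/2},\qquad qT^d\gtrsim_\delta(\log N)^d,
\end{equation}
for which the following holds. Set $r_0:=2^{t_0-2n}$, $w_0:=2^{t_0}$,
$r_1:=2^Tr_0$ and $w_1:=2^Tw_0$. Let $\nu_1,\nu_2,\nu_3$ be the
restrictions of $\nu$ to the sets where $p(y):=\nu(B(y,r_1))$ lies in
$[0,2w_0]$, $(2w_0,w_1]$ and $(w_1,\infty)$, respectively. Then
\begin{equation}\label{eq:split}
\begin{aligned}
 Q_{\nu_1}(r_0)&\geq(1-3\delta)q,&\qquad
 Q_{\nu_1+\nu_2}(r_1)&\leq(1+\delta)q,\\ Q_{\nu_2}(r_1)&\leq2\delta q,&
 \nu_3(\T)&\leq2\delta qN/w_1 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The sequence
\[
 \Phi_t:=\frac1N\int_\T\min\{\nu(B(y,2^{t-2n})),2^t\}\dd\nu(y),
 \qquad0\leq t\leq n,
\]
is nondecreasing. The inequality $\gamma\min\{\gamma,1\}\geq\gamma-1/4$
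gives $\Phi_0\geq3/4$, and \eqref{eq:apriori} gives
$\Phi_n\lesssim\Lambda$. The sets
$\{t:(1+\delta)^l\leq\frac43\Phi_t<(1+\delta)^{l+1}\}$, $l\geq0$, partition
$\{0,\dots,n\}$ into intervals. For some $l$, the interval has at least
$c_\delta n(1+\delta)^{-l/(2d+2)}$ elements. We write it as
$\{t_0,\dots,t_0+T\}$ and put $q:=\Phi_{t_0}$. Then
$T+1\gtrsim_\delta nq^{-1/(2d+2)}$, which implies \eqref{eq:window}.

The bound $\Phi_{t_0+T}\leq(1+\delta)q$ gives the second inequality in
\eqref{eq:split}. Where $p>2w_0$, the integrand of
$\Phi_{t_0+T}-\Phi_{t_0}$ is at least $\frac12\min\{p,w_1\}$. Hence
\[
 \frac1N\int_\T\min\{p,w_1\}\dd(\nu_2+\nu_3)\leq2\delta q .
\]
This proves the last two inequalities, and also
$w_0(\nu_2+\nu_3)(\T)\leq\delta qN$. Every ball of radius $r_0$ has
$\nu_1$-mass at most $2w_0$, since $2r_0\leq r_1$. Therefore
\[
 q\leq Q_{\nu_1}(r_0)
 +\frac1N\int_\T\bigl(\nu_1(B(y,r_0))+w_0\bigr)\dd(\nu_2+\nu_3)(y)
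 \leq Q_{\nu_1}(r_0)+3\delta q . \qedhere
\]
\end{proof}

We shall work near the middle of this range. Set
\[
 \Gamma:=2^{T/(40d)},\qquad b_*:=2^{T/2}r_0,\qquad a_*:=2^{2n/(d-1)} .
\]
By \eqref{eq:window}, $\Gamma\geq\Lambda$ for large $N$. Moreover,
$a_*\leq\sqrt M$ and $a_*^{d-1}b_*=2^{T/2}w_0$. We say that a shape has
\emph{order $s$} if $a_1/a_*,\dots,a_{d-1}/a_*$ and $b/b_*$ all lie in
$[\Gamma^{-s},\Gamma^s]$. Every shape of order $10$ satisfies
\begin{equation}\label{eq:range}
 a_1,\dots,a_{d-1}\geq1,\qquad
 \Gamma^{30}r_0\leq b\leq\Gamma^{-30}r_1,\qquad
 \Gamma w_0\leq m\leq w_1,\qquad mb\leq1 .
\end{equation}

\section{Localization at one shape}\label{sec:local}

A \emph{bump of shape $a$} is a function
$k(y)=\kappa(y_1/a_1,\dots,y_d/a_d)$, where $\kappa$ belongs to a bounded
subset of $C_c^\infty(\R^d)$ depending only on $P$. It satisfies
\begin{equation}\label{eq:bump}
 |\widehat k(\xi)|\lesssim m\Bigl(1+\sum_ja_j|\xi_j|\Bigr)^{-4d}.
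\end{equation}
We call $k$ \emph{cancellative} if $\int k\dd y_d\equiv0$. In that case
\eqref{eq:bump} holds with the extra factor $\min\{1,b|\xi_d|\}$. We start
with upper bounds for mean squares.

\begin{lemma}\label{lem:energy}
If $k$ is a bump whose shape has order $10$, then
$\|T_k\sigma\|_2^2\lesssim\Lambda m$. If $k$ is also cancellative and
$0\leq\eta\leq\nu$, then
\[
 \|T_k\eta\|_2^2\lesssim m\bigl(Q_\eta(r_1)+\Gamma^{-1}\bigr).
\]
\end{lemma}

\begin{proof}
For $\omega\in\Sph^{d-1}$, \eqref{eq:bump} gives
\[
 |\widehat k(\rho\omega)|^2\lesssim
 m^2(1+b\rho)^{-2}\prod_{j<d}(1+a_j\rho|\omega_j|)^{-2}.
\]
On the part of the sphere where $|\omega_l|$ is the largest coordinate, we
use the other coordinates as parameters. Each factor of the product then
contributes $O(1/(a_j\rho))$, so
\[
 \int_{\Sph^{d-1}}|\widehat k(\rho\omega)|^2\dd\omega
 \lesssim mb\rho^{1-d}(1+b\rho)^{-2}.
\]
Thus the frequencies $1/(2r)<|\xi|\leq1/r$ contribute at most
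$Cm\min\{b/r,r/b\}S_\eta(r)$ to \eqref{eq:parseval}. Summation over dyadic
$r$ and \eqref{eq:apriori} prove the first assertion.

For the second we use \eqref{eq:SQ} and \eqref{eq:apriori}. The scales
$r\leq r_1$ contribute $O(mQ_\eta(r_1))$, and the scales $r_1<r\leq1$
contribute $O(m\Lambda b/r_1)$. For $|\xi|\leq1$, cancellation gives
$|\widehat k(\xi)|\lesssim mb|\xi|$, so these frequencies contribute
$O(m^2b^2\Lambda)$. By \eqref{eq:range}, the last two terms are
$O(m/\Gamma)$.
\end{proof}

The next lemma is the first rotation argument. An overfull box remains
overfull when it is thickened and slightly tilted. Its contribution can
therefore be compared with that of a much larger set of orientations.

\begin{lemma}\label{lem:heavy}
Let $L_0:=2\cdot4^d$. If $a$ has order $8$ and
$X(g):=(\nu_1+\nu_2)(gB_a)$, then
\begin{equation}\label{eq:heavy1}
 \E\bigl[X^2\one_{\{X>L_0m\}}\bigr]\lesssim qm .
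\end{equation}
If $a$ has order $5$ and $X_a(g):=\nu_1(gB_a)$, then
\begin{equation}\label{eq:heavy2}
 \E\bigl[X_a^2\one_{\{X_a>Lm\}}\bigr]\lesssim\frac{qm}{L},
 \qquad L_0\leq L\leq\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: The bound without gain.}
Take a bump with $\one_{B_a}\leq k\leq\one_{2B_a}$ and set
$k_h(y):=(b/h)k(y_1,\dots,y_{d-1},by_d/h)$. The difference $k_h-k_{2h}$ is
$b/h$ times a cancellative bump with volume parameter $mh/b$. Let
$h_*=2^lb\simeq\Lambda b$. Lemma~\ref{lem:energy} and \eqref{eq:split} give
\[
 \|T_{k_h-k_{2h}}(\nu_1+\nu_2)\|_2^2\lesssim qmb/h\quad(b\leq h\leq h_*),
 \qquad\|T_{k_{h_*}}\sigma\|_2^2\lesssim m .
\]
By positivity, $T_{k_{h_*}}(\nu_1+\nu_2)\leq4^dm+T_{k_{h_*}}\sigma$.
Telescoping shows that $X\leq4^dm+X'$ with $\|X'\|_2^2\lesssim qm$, and
\eqref{eq:heavy1} follows.

\textbf{Step 2: Centering at the atoms.}
For $s>0$, define
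\[
 \mathcal H(a,s):=\frac1N\int_\T\int_{\SO(d)}
 X_a(y,O)\one_{\{X_a(y,O)>s\}}\dd O\dd\nu_1(y).
\]
If $y\in x+OB_a$, then each of $x+OB_a$ and $y+OB_a$ lies in the double of
the other. Fubini's theorem gives
\begin{equation}\label{eq:palm}
 \E\bigl[X_a^2\one_{\{X_a>s\}}\bigr]\lesssim m\mathcal H(2a,s),\qquad
 m\mathcal H(a,s)\lesssim\E\bigl[X_{2a}^2\one_{\{X_{2a}>s\}}\bigr].
\end{equation}

\textbf{Step 3: Tilting.}
We put $s:=Lm$, $H:=Lb/(8^dL_0)$ and $a^H:=(4a_1,\dots,4a_{d-1},2H)$. We
may assume $H\geq2b$, since otherwise $L\simeq1$ and \eqref{eq:heavy1}
suffices. We claim that
\begin{equation}\label{eq:tilt}
 \mathcal H(2a,s)\lesssim(b/H)\,\mathcal H(a^H,s/2).
\end{equation}
Fix an atom $y$ of $\nu_1$. For another atom $y'$, write $z=O^{-1}(y'-y)$
and $|z|_a:=\max_{j<d}|z_j|/a_j$. When $X_{2a}(y,O)>s$, let $t(O)$ be the
smallest median of $|z|_a$ with respect to $\nu_1$ restricted to
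$y+OB_{2a}$. The inner part $\{|z|_a\leq t(O)\}$ of this box has mass
greater than $s/2>2w_0$. By the definition of $\nu_1$, it is not contained
in $B(y,r_1)$. Hence $t(O)\max_ja_j\gtrsim r_1$, and for large $N$
\begin{equation}\label{eq:median}
 t(O)a_i\geq c\Gamma^{-10}r_1\geq H,\qquad i<d .
\end{equation}
For $i<d$, let $\mathcal O_i(y')$ be the set of $O$ for which
\[
 X_{2a}(y,O)>s,\qquad z\in B_{2a},\qquad|z_i|/a_i\geq t(O).
\]
The outer part $\{|z|_a\geq t(O)\}$ also carries at least half of the mass,
so
\begin{equation}\label{eq:outer}
 \int X_{2a}(y,O)\one_{\{X_{2a}(y,O)>s\}}\dd O
 \leq2\sum_{i<d}\int|\mathcal O_i(y')|\dd\nu_1(y').
\end{equation}

Let $\Theta_\theta$ be the rotation through $\theta$ in the plane of
$e_i,e_d$, and consider a circle $\{O\Theta_\theta\}$ with
$O\in\mathcal O_i(y')$. The number $\varrho=(z_i^2+z_d^2)^{1/2}$ is
constant on the circle, and $\varrho\geq H$ by \eqref{eq:median}. The
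condition $|z_d|\leq2b$ confines $\mathcal O_i(y')$ to a proportion
$O(b/\varrho)$ of the circle.

At $\theta=0$, both $y'$ and the atoms of the inner part have $i$th
coordinate at most $\varrho$ in modulus. For $|\theta|\leq H/\varrho$ their
last coordinates are thus at most $2b+H\leq2H$ in modulus. They all lie in
$y+O\Theta_\theta B_{a^H}$. This arc, whose length is $2H/\varrho$, is
therefore contained in
\[
 \mathcal O'(y'):=\{O':y'\in y+O'B_{a^H},\ X_{a^H}(y,O')>s/2\}.
\]
Averaging over the circles gives
$|\mathcal O_i(y')|\lesssim(b/H)|\mathcal O'(y')|$. We insert this in
\eqref{eq:outer} and integrate in $y$ to obtain \eqref{eq:tilt}.

The shape $2a^H$ has order $8$ and volume parameter $s/(2L_0)$. Hence
\eqref{eq:palm} and \eqref{eq:heavy1} give
$\mathcal H(a^H,s/2)\lesssim q$. Together with \eqref{eq:palm} and
\eqref{eq:tilt}, this proves \eqref{eq:heavy2}.
\end{proof}

We now choose the test functions. Let $\mathcal S$ consist of the shapes
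with dyadic entries such that
\[
 \Gamma^{-j/d}\leq a_j/a_*\leq\Gamma^{-(j-1/2)/d}\quad(j<d),\qquad
 \Gamma^{-1}\leq b/b_*\leq1 .
\]
These shapes have order $1$, and $\#\mathcal S\simeq T^d$. For large $N$,
both \eqref{eq:corner} and \eqref{eq:nonvanishing} apply to them. We fix a
nonzero $\varphi_0\geq0$ in $C_c^\infty((-1,1)^d)$ and put
$\varphi:=\partial_d\varphi_0$. Then $\widehat\varphi$ has no zeros in
$[c_0,4c_0]^d$. For $a\in\mathcal S$ we define
\begin{gather*}
 \varphi_a(u):=m^{-1}\varphi(u_1/a_1,\dots,u_d/a_d),\qquad
 k_a:=\chi_a*\varphi_a,\\
 Y_a:=T_{k_a}\sigma=T_{k_a}\nu,\qquad Y_a^1:=T_{k_a}\nu_1 .
\end{gather*}
The function $k_a$ is a cancellative bump of shape $a$, supported in
$C_1B_a$ with $C_1:=C_0+1$. The following lemma finds a sufficiently large
set on which it detects an error.

\begin{lemma}\label{lem:level}
For a suitable $\delta=\delta(P)$ there is a constant $C_2$ with the
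following property. For every $a\in\mathcal S$ there is $\beta=2^{-j}$,
$j\geq1$, such that
\[
 Z_a:=\{g:|Y_a(g)|>\beta m,\ |Y_a^1(g)|>\beta m,\
 \nu(g(2C_1B_a))\leq C_2m\}
\]
satisfies
\begin{equation}\label{eq:Z}
 \beta^{-3/2}\frac qm\lesssim\Prob(Z_a)\lesssim\beta^{-2}\frac qm .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:energy} and Chebyshev's
inequality. We prove the lower bound.

\textbf{Step 1: The mean square.}
Suppose that $2c_0\leq b|\xi|\leq3c_0$. The rotations $O$ for which $O\xi$
lies in the box of \eqref{eq:nonvanishing} have measure at least
$c\prod_{j<d}(b/a_j)=cb^d/m$. Thus
$\int|\widehat k_a(O\xi)|^2\dd O\gtrsim mb^d$. Fix a nonzero radial
Schwartz function $\psi$ with $0\leq\widehat\psi\leq1$ and $\widehat\psi$
supported in $\{2c_0\leq|\xi|\leq3c_0\}$. Then $\psi(0)>0$, and
\eqref{eq:parseval} gives
\[
 \|Y_a^1\|_2^2\gtrsim mb^d\sum_\xi\widehat\psi(b\xi)|\widehat\nu_1(\xi)|^2
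 =\frac mN\int_\T\int_{\R^d}\psi\Bigl(\frac{y-y'}b\Bigr)
 \dd\nu_1(y')\dd\nu_1(y).
\]
We split the pairs at the distances $r_0$ and $r_1$. By \eqref{eq:apriori},
\eqref{eq:split} and \eqref{eq:range}, the right side is at least
\[
 m\Bigl(\frac{\psi(0)}4q-C\delta q
 -C\sum_{r\geq r_1\text{ dyadic}}(b/r)^{d+1}(\Lambda+r^d)\Bigr).
\]
The sum is $O(\Gamma^{-1})$. Hence $\|Y_a^1\|_2^2\gtrsim qm$, uniformly for
small $\delta$.

\textbf{Step 2: Truncation.}
Since $|Y_a^1|\lesssim X_{C_1a}$, we can apply \eqref{eq:heavy2} with a
large constant $L$. It follows that
$\E\min\{|Y_a^1|,m\}^2\geq c_1qm$, where $c_1>0$ does not depend on
$\delta$. On the other hand, Lemma~\ref{lem:energy}, \eqref{eq:split} and
$m\leq w_1$ give
\[
 \E\min\{|Y_a-Y_a^1|,m\}^2
 \lesssim\|T_{k_a}\nu_2\|_2^2+m\E|T_{k_a}\nu_3|
 \lesssim(\delta q+\Gamma^{-1})m .
\]
We now fix $\delta$ small enough. The function
$Y:=\min\{|Y_a|,|Y_a^1|,m\}$ then satisfies
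\[
 qm\lesssim\E Y^2\leq4m^2\sum_{j\geq1}4^{-j}\Prob(Y>2^{-j}m).
\]
As $\sum_j2^{-j/2}<\infty$, some $\beta=2^{-j}$ satisfies
$\Prob(Y>\beta m)\geq c_2\beta^{-3/2}q/m$. Finally, \eqref{eq:heavy1} for
$\nu_1+\nu_2$ and Markov's inequality for $\nu_3$ show that, for large
$C_2$,
\[
 \Prob\{\nu(g(2C_1B_a))>C_2m\}\lesssim\frac q{C_2m}.
\]
We choose $C_2$ so that this probability is at most $c_2q/(2m)$.
\end{proof}

The second rotation argument shows that $Z_a$ is dispersed by tilts through
angles much larger than $b/a_i$. For $i<d$, let $\Theta_\theta$ again be
the rotation in the plane of $e_i,e_d$. We introduce the self-adjoint
averaging operators
\[
 \mathcal M_af(g):=\frac1{|C_1B_a|}\int_{C_1B_a}f(g\tau_u)\dd u,\qquad
 \mathcal R_{i,\alpha}f(g):=\frac1{2\alpha}\int_{-\alpha}^{\alpha}
 f(g\Theta_\theta)\dd\theta,
\]
and set $W_a:=\mathcal M_a\one_{Z_a}$.

\begin{lemma}\label{lem:disperse}
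Let $a\in\mathcal S$, $i<d$, $L_0^3\leq K\leq\Gamma^2$ and
$\alpha=Kb/a_i$. Then
\[
 \|\mathcal R_{i,\alpha}W_a\|_2^2\lesssim\beta^{-4}K^{-1/6}\frac qm .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Expansion of the square.}
By self-adjointness,
\[
 \|\mathcal R_{i,\alpha}W_a\|_2^2=\E[\one_{Z_a}\pi],\qquad
 \pi:=\mathcal M_a\mathcal R_{i,\alpha}^2\mathcal M_a\one_{Z_a}.
\]
Here $\pi(g)$ is the probability that $g\tau_p\Theta_\theta\in Z_a$, where
$p=u+\Theta_\theta u'$. The variables $u,u',\theta$ are independent, $u$
and $u'$ are uniform in $C_1B_a$, and $\theta$ has density at most
$1/(2\alpha)$ on $[-2\alpha,2\alpha]$. The angle $\alpha$ is small by
\eqref{eq:range}.

Two planar strips of width $O(b)$ meeting at angle $\theta$ intersect in
area $O(b^2/|\theta|)$. Given $\theta$, the density of $p$ is therefore
$O(b/(ma_i|\theta|))$. Let $0<\varepsilon<1$. The event
$|\theta|\leq\varepsilon\alpha$ has probability at most $\varepsilon$, and
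outside it this density is $O(1/(\varepsilon Km))$.

All the kernels $k_a(\Theta_\theta^{-1}(\cdot-p))$ are supported in
$U:=CB_{(a_1,\dots,a_{d-1},Kb)}$. Let $\eta$ be the restriction to $U$ of
the pullback of $\nu_1$ by $g$, and let $\widehat\eta$ denote its Fourier
transform on $\R^d$. Since $\one_{Z_a}\leq(\beta m)^{-2}|Y_a^1|^2$,
Plancherel's theorem in $p$ gives
\begin{equation}\label{eq:pi}
 \pi(g)\lesssim\varepsilon+\frac1{\varepsilon\beta^2Km^3}
 \int_{\R^d}|\widehat\eta(\xi)|^2\,\frac1\alpha\int_{-2\alpha}^{2\alpha}
 |\widehat k_a(\Theta_\theta^{-1}\xi)|^2\dd\theta\dd\xi .
\end{equation}

\textbf{Step 2: The angular average.}
Let $\tilde a$ be obtained from $a$ by replacing $a_i$ with $a_i/K$. This
shape has order $3$ and volume parameter $m/K$. Put
$\zeta=\Theta_\theta^{-1}\xi$ and $\varrho=(\xi_i^2+\xi_d^2)^{1/2}$. Since
$\alpha\tilde a_i=b$, we have
$\sum_j\tilde a_j|\xi_j|\lesssim\sum_ja_j|\zeta_j|$. The cancellative form
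of \eqref{eq:bump} thus yields
\[
 |\widehat k_a(\zeta)|^2\lesssim m^2\,b\varrho\,(1+a_i|\zeta_i|)^{-2}
 \prod_j(1+\tilde a_j^2\xi_j^2)^{-1}.
\]
The integral of $(1+a_i|\zeta_i|)^{-2}$ over a full circle is
$O(1/(a_i\varrho))$. The angular average in \eqref{eq:pi} is therefore at
most $Cm^2K^{-1}\prod_j(1+\tilde a_j^2\xi_j^2)^{-1}$.

We tile $\R^d$ by boxes $J$ with side lengths $\tilde a_j$. Fourier
inversion and the inequality $2\eta(J)\eta(J')\leq\eta(J)^2+\eta(J')^2$
give
\begin{align*}
 \int\frac{|\widehat\eta(\xi)|^2\dd\xi}{\prod_j(1+\tilde a_j^2\xi_j^2)}
 &\simeq\frac Km\iint e^{-\sum_j|y_j-y_j'|/\tilde a_j}\dd\eta(y)\dd\eta(y')\\
 &\lesssim\frac Km\sum_J\eta(J)^2
 \lesssim\frac{K^2}{m^2}\int_{2U}X_{\tilde a}(g\tau_v)^2\dd v .
\end{align*}
Because $|2U|\simeq Km$, we arrive at
\begin{equation}\label{eq:pi2}
 \pi(g)\lesssim\varepsilon+\frac K{\varepsilon\beta^2m^2}\cdot
 \frac1{|2U|}\int_{2U}X_{\tilde a}(g\tau_v)^2\dd v .
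\end{equation}

\textbf{Step 3: Choice of the parameters.}
We split $X_{\tilde a}$ at the height $Lm/K$, where $L:=K^{1/3}$. The upper
part is controlled by \eqref{eq:heavy2} and the invariance of $\Prob$.
Hence \eqref{eq:pi2} gives
\[
 \E[\one_{Z_a}\pi]\lesssim
 \Bigl(\varepsilon+\frac{L^2}{\varepsilon\beta^2K}\Bigr)\Prob(Z_a)
 +\frac q{\varepsilon\beta^2Lm}.
\]
The choice $\varepsilon=K^{-1/6}$ and \eqref{eq:Z} finish the proof.
\end{proof}

\section{Lower bound for polytopes and sharpness}\label{sec:polytope}

It remains to add the contributions of the shapes. Shapes of equal volume
are separated by Lemma~\ref{lem:disperse}. Shapes of different volumes are
separated by the size of $F$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:polytope}]
\textbf{Step 1: Selection of the shapes.}
Since $\sum_j2^{-j/4}<\infty$, there is $j\geq1$ such that
Lemma~\ref{lem:level} holds with $\beta=2^{-j}$ for at least
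$c2^{-j/4}T^d$ shapes. Let $C_3$ be a large integer, to be fixed below. We
sort these shapes by the residues of $\log_2a_1,\dots,\log_2a_d$ modulo
$C_3j$. The largest class $\mathcal A$ satisfies
\begin{equation}\label{eq:count}
 \#\mathcal A\gtrsim2^{-j/4}(C_3j)^{-d}T^d .
\end{equation}
Let $\mathcal A_m$ consist of its members with volume parameter $m$.

\textbf{Step 2: The contribution of one shape.}
Let $a\in\mathcal A_m$ and $g\in Z_a$. The last condition defining $Z_a$
gives $|T_{\chi_a}\sigma(g\tau_u)|\lesssim m$ for $u\in B_a$. Since
$Y_a(g)=\int T_{\chi_a}\sigma(g\tau_u)\varphi_a(u)\dd u$, we obtain from
\eqref{eq:corner}, for almost every such $g$,
\[
 \beta m\lesssim\int\min\{|T_{\chi_a}\sigma(g\tau_u)|,m\}|\varphi_a(u)|\dd u
 \lesssim\mathcal M_a(\min\{F,m\})(g).
\]
For a small constant $c_3$, the inequality remains true with $\min\{F,m\}$
replaced by
\[
 F_m:=\min\{F,m\}\one_{\{F>c_3\beta m\}}.
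\]
Integrating over $Z_a$ and using \eqref{eq:Z}, we find
\begin{equation}\label{eq:oneshape}
 \E[F_mW_a]\gtrsim\beta m\,\Prob(Z_a)\gtrsim\beta^{-1/2}q .
\end{equation}

\textbf{Step 3: The overlap of two shapes.}
Let $a\neq a'$ belong to $\mathcal A_m$, and put
$\Delta:=\max_l|\log_2(a_l'/a_l)|\geq C_3j$. These $d$ logarithms sum to
zero, so one of them differs from the last by at least $\Delta/2$. After
exchanging $a$ and $a'$ if necessary, there is $i<d$ with
\[
 2^{\Delta/2}\leq\frac{a_i'/b'}{a_i/b}\leq\Gamma^2 .
\]
Set $\alpha:=c_4\beta b/a_i$ and $Z_a^+:=\{|Y_a^1|>\beta m/2\}$, where
$0<c_4<1$ is small. We claim that
\begin{equation}\label{eq:stable}
 W_a\leq\mathcal R_{i,\alpha}\mathcal M_a\one_{Z_a^+}.
\end{equation}
Indeed, let $u\in C_1B_a$, $|\theta|\leq\alpha$ and $g\tau_u\in Z_a$. The
motion $g\Theta_\theta\tau_u$ differs from $g\tau_u$ by a rotation through
$\theta$ about the point $-u$. In the coordinates $y_l/a_l$, this rotation
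moves the points of $2C_1B_a$ by $O(c_4\beta)$. It changes $k_a$ by
$O(c_4\beta)$ in the uniform norm and keeps its support inside $2C_1B_a$.
By the mass condition in $Z_a$, it changes $Y_a^1$ by $O(c_4\beta m)$. Thus
$g\Theta_\theta\tau_u\in Z_a^+$ for small $c_4$, which proves
\eqref{eq:stable}.

We have $\alpha=Kb'/a_i'$ with $c_4\beta2^{\Delta/2}\leq K\leq\Gamma^2$,
and $K\geq L_0^3$ if $C_3$ is large. Lemma~\ref{lem:energy} gives
$\Prob(Z_a^+)\lesssim\beta^{-2}q/m$. By \eqref{eq:stable}, the
Cauchy--Schwarz inequality and Lemma~\ref{lem:disperse} applied to $a'$,
\begin{equation}\label{eq:overlap}
 \E[W_aW_{a'}]\leq\Prob(Z_a^+)^{1/2}\|\mathcal R_{i,\alpha}W_{a'}\|_2
 \lesssim\beta^{-4}2^{-\Delta/24}\frac qm .
\end{equation}

\textbf{Step 4: Summation over shapes and volumes.}
As $0\leq W_a\leq1$, Bonferroni's inequality gives
$\sum_aW_a\leq1+\sum_{a\neq a'}W_aW_{a'}$, with sums over $\mathcal A_m$.
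We multiply by $F_m\leq m$ and use \eqref{eq:oneshape} and
\eqref{eq:overlap}. There are $O(\Delta^d)$ shapes at distance $\Delta$
from a given one, so
\[
 \E F_m\geq q\,\#\mathcal A_m
 \Bigl(c\beta^{-1/2}-C\beta^{-4}\sum_{\Delta\geq C_3j}
 \Delta^d2^{-\Delta/24}\Bigr).
\]
We fix $C_3$ so large that the bracket is at least $\frac c2\beta^{-1/2}$
for every $j\geq1$.

At each point, the dyadic values $m\leq F$ contribute at most $2F$ to
$\sum_mF_m$. Only $O(j)$ larger values give a nonzero term, and each such
term equals $F$. Hence $\sum_mF_m\lesssim jF$. By \eqref{eq:count} and
\eqref{eq:window},
\[
 \D=\E F\gtrsim j^{-1}2^{j/2}q\,\#\mathcal A
 \gtrsim\frac{2^{j/4}}{j^{d+1}}\,qT^d\gtrsim(\log N)^d . \qedhere
\]
\end{proof}

\subsection{Sharpness of the exponent}
We use the following estimates from \cite{BCT}. For every polytope $P$ and
all $\rho>0$,
\[
 \int_{\Sph^{d-1}}|\widehat{\one_P}(\rho\omega)|\dd\omega
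 \lesssim\frac{\log^{d-1}(2+\rho)}{\rho^d},\qquad
 \int_{\Sph^{d-1}}|\widehat{\one_P}(\rho\omega)|^2\dd\omega
 \lesssim\rho^{-d-1}.
\]
Consider the grid $l^{-1}\Z^d$, which has $l^d$ points in the unit torus,
and put $\rho=\lambda l$. As a function of $x$, its discrepancy has Fourier
coefficients of modulus $\rho^d|\widehat{\one_P}(2\pi\rho O^{-1}z)|$,
indexed by $z\in\Z^d\setminus\{0\}$. We use the triangle inequality for
$|z|\leq l^d$ and Parseval's identity for the remaining terms. The $L^1$
discrepancy of the grid is at most a constant times
\[
 \sum_{0<|z|\leq l^d}\frac{\log^{d-1}(2l)}{|z|^d}
 +\Bigl(\sum_{|z|>l^d}\frac{l^{d-1}}{|z|^{d+1}}\Bigr)^{1/2}
 \lesssim\log^d(2l).
\]
By the Hilbert--Waring theorem, every $N$ is a sum of $O_d(1)$ positive
$d$th powers. A union of disjoint translates of the corresponding grids has
$N$ points and discrepancy $O((\log N)^d)$. This completes the proof of
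Theorem~\ref{thm:polytope}.

\section{Lower bound for half-spaces and sharpness}\label{sec:half}

A half-space has no vertex, so only the thickness of the test function can
be varied. The Fourier--Radon formula now takes the place of
Lemma~\ref{lem:corner}, and the first rotation argument suffices.

\subsection{Proof of the lower bound in Theorem~\ref{thm:half}}
The distance $\SW$ in $\R^d$ is the average of the corresponding distances
between projections onto two-dimensional subspaces. These projections of
$\mu$ have uniformly bounded supports and densities. We may therefore
assume $d=2$. Write
\[
 D(\omega,t):=(\nu-\mu)\{\omega\cdot y\leq t\},\qquad I:=\SW(\mu,\nu).
\]
Let $L$ bound the densities of the one-dimensional projections of $\mu$. At
least half of each projection lies at distance at least $1/(4LN)$ from the
projected atoms. Since $\int|D(\omega,t)|\dd t$ is the transport distance
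between the projections, $I\gtrsim1/N$. We may thus assume that $N$ is
large and $I\leq(\log N)/N$. With $K:=6L+4$, define
\begin{gather*}
 X(y,\omega,h):=\nu\{y':|\omega\cdot(y'-y)|\leq h\},\\
 r(y,\omega):=\sup\bigl(\{0\}\cup\{h>0:X(y,\omega,h)>Kh\}\bigr).
\end{gather*}
Then $X(y,\omega,h)\leq Kh$ for all $h\geq r(y,\omega)$. All sums over $h$
below run through the dyadic numbers.

\textbf{Step 1: Overfull strips force discrepancy.}
Fix $\omega$, and let $A_h$ be the set of atoms with $h<r(y,\omega)\leq2h$.
Choose a maximal $10h$-separated set of numbers $t=\omega\cdot y$ with
$y\in A_h$. If it has $n_h$ elements, then $\nu(A_h)\leq10Khn_h$.

Across each interval $[t-2h,t+2h]$, the function $D(\omega,\cdot)$
increases by more than $(K-4L)h$. Moreover, $s\mapsto D(\omega,s)+Ls$ is
nondecreasing. Hence $D>h$ on $(t+2h,t+3h)$ or $D<-h$ on $(t-3h,t-2h)$. It
follows that $hn_h\leq|\{s:|D(\omega,s)|>h\}|$. Summing $2h\nu(A_h)$ over
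$h$ and integrating in $\omega$, we obtain
\begin{equation}\label{eq:r}
 \iint r(y,\omega)\dd\omega\dd\nu(y)\lesssim I .
\end{equation}
Let $\nu_h$ be the restriction of $\nu$ to the atoms with
$\nu(B(y,10h))\leq10Kh$. Every other atom has $r(y,\omega)\geq10h$ for all
$\omega$. Thus \eqref{eq:r} implies
\begin{equation}\label{eq:bad}
 \sum_hh\,(\nu-\nu_h)(\R^2)\lesssim I .
\end{equation}

\textbf{Step 2: Tilting.}
We claim that
\begin{equation}\label{eq:strips}
 \sum_h\iint X(y,\omega,h)\one_{\{X(y,\omega,h)>20Kh\}}
 \dd\omega\dd\nu_h(y)\lesssim I .
\end{equation}
Suppose that $y$ is an atom of $\nu_h$ and $X(y,\omega,h)>20Kh$. Let $\ell$
be the smallest median of $|y'-y|$ with respect to $\nu$ restricted to this
strip. The inner part $\{|y'-y|\leq\ell\}$ has mass greater than $10Kh$, so
$\ell>10h$. At the cost of a factor two, we count only the atoms
$y'=y+z$ in the outer part $\{|z|\geq\ell\}$.

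Fix $y$ and $z$. At scale $h$, this pair is counted for a set of directions
of measure $O(h/|z|)$. Its total count is therefore $O(H/|z|)$, where $H$
is the largest scale at which it is counted, say in the direction $\omega$.
If $|\omega'\cdot z|\leq H$, then $\omega'$ or $-\omega'$ is within
$3H/|z|$ of $\omega$. The inner part then shows that
$X(y,\omega',4H)>10KH$, whence $r(y,\omega')\geq4H$. Consequently
\[
 H/|z|\lesssim|\{\omega':|\omega'\cdot z|\leq r(y,\omega')\}| .
\]
The integral of the right side in $y'$ equals
$\int X(y,\omega',r(y,\omega'))\dd\omega'$, which is at most
$K\int r(y,\omega')\dd\omega'$. Now \eqref{eq:r} proves \eqref{eq:strips}.

\textbf{Step 3: Summation over dyadic scales.}
For the strip $\Sigma=\{y:t<\omega\cdot y\leq t+h\}$, put
\[
 v_h(\omega,t):=(\nu_h-\mu)(\Sigma),\qquad
 E(h):=\frac1h\iint v_h^2\dd t\dd\omega .
\]
If $\nu_h(\Sigma)\leq20Kh$, then $|v_h|\lesssim h$. Otherwise
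$|v_h|\leq\nu_h(\Sigma)$. Hence
\begin{align*}
 v_h^2\lesssim{}&\min\{|D(\omega,t)|,h\}^2+\min\{|D(\omega,t+h)|,h\}^2\\
 &+h\,(\nu-\nu_h)(\Sigma)+\nu_h(\Sigma)^2\one_{\{\nu_h(\Sigma)>20Kh\}} .
\end{align*}
For the first two terms we use $\sum_hh^{-1}\min\{s,h\}^2\lesssim s$. The
last two are handled by Fubini's theorem, \eqref{eq:bad} and
\eqref{eq:strips}. We obtain
\begin{equation}\label{eq:sumE}
 \sum_hE(h)\lesssim I .
\end{equation}

\textbf{Step 4: The contribution of one scale.}
Fix an even Schwartz function $\psi\geq0$ with $\psi(0)=1$ and
$\widehat\psi$ supported in the unit disc. Write $\sigma_h=\nu_h-\mu$. The
Fourier slice theorem and polar coordinates give
\begin{align*}
 E(h)&\simeq\frac1h\int_{\R^2}\frac{\sin^2(h|\xi|/2)}{|\xi|^3}
 |\widehat\sigma_h(\xi)|^2\dd\xi
 \gtrsim h^2\int_{|\xi|\leq1/h}|\widehat\sigma_h(\xi)|^2\dd\xi\\
 &\gtrsim\iint\psi\Bigl(\frac{y-y'}h\Bigr)\dd\sigma_h(y)\dd\sigma_h(y')
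 \geq\frac{\nu_h(\R^2)^2}N-Ch^2 .
\end{align*}
In the last step we kept the diagonal terms and used the bounded density of
$\mu$ for the mixed terms. For $N^{-3/4}\leq h\leq N^{-2/3}$,
\eqref{eq:bad} gives $\nu_h(\R^2)\geq1/2$, so $E(h)\gtrsim1/N$. There are
at least $c\log N$ such scales, and \eqref{eq:sumE} yields
$I\gtrsim(\log N)/N$.

\subsection{Sharpness for smooth densities}
Let $d\geq2$ and let $\mu$ have density $f\in C_c^\infty(\R^d)$. For a
large integer $l$ and $x\in[0,1)^d$, set
\[
 \nu_x:=l^{-d}\sum_{y\in l^{-1}(x+\Z^d)}f(y)\delta_y .
\]
This measure has $O(l^d)$ atoms. By Poisson summation, its mass is
$1+O(l^{-d})$. For $z\in\Z^d\setminus\{0\}$, the $z$th Fourier coefficient
of $x\mapsto(\nu_x-\mu)\{\omega\cdot y\leq t\}$ is
\[
 c_z(\omega,t)=\int_{\omega\cdot y\leq t}f(y)e^{-i\xi\cdot y}\dd y,
 \qquad\xi=2\pi lz,
\]
and the coefficient at $z=0$ vanishes. Integration by parts, once in the
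normal direction and repeatedly in tangential directions, gives
\[
 |c_z(\omega,t)|\lesssim
 |\xi|^{-1}\bigl(1+|\xi-(\xi\cdot\omega)\omega|\bigr)^{-d}.
\]
Thus $\int|c_z|\dd\omega\lesssim|\xi|^{-d}$ and
$\int|c_z|^2\dd\omega\lesssim|\xi|^{-d-1}$. Splitting the series at
$|z|=l^d$ as in Section~\ref{sec:polytope}, we find, uniformly in $t$,
\[
 \iint\bigl|(\nu_x-\mu)\{\omega\cdot y\leq t\}\bigr|\dd x\dd\omega
 \lesssim l^{-d}\log l .
\]
Normalizing $\nu_x$ to mass one changes the integrand by $O(l^{-d})$ and
makes it vanish outside a bounded range of $t$. For some $x$, the
normalized measure therefore has distance $O(l^{-d}\log l)$ from $\mu$. The
choice $l=\lfloor cN^{1/d}\rfloor$ proves the upper bound for large $N$.
For bounded $N$, a single atom suffices. This completes the proof of
Theorem~\ref{thm:half}.

\section{Conclusion}\label{sec:conclusion}

The least $L^1$ discrepancy of $N$ points with respect to the similar
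copies of a convex polytope in $\R^d$ has order $(\log N)^d$, with or
without nonnegative weights. The exponent counts the independent side
lengths of the bumps that these copies represent at bounded cost. For
half-spaces the same principle gives one logarithm, and this determines the
quantization rate of smooth compactly supported densities in the sliced
$1$-Wasserstein distance.

Three questions are left open here. The first is the exact order for
half-spaces with equal weights. The second is whether the average over
dilations in \eqref{eq:D} can be removed; we used it to isolate one vertex.
The third is whether the lower bounds persist for weights of both signs,
since our treatment of overfull boxes relies on positivity.

\end{document}
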